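\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Mob}{{\mathrm{PSL}(2,\R)}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The cost of conjugating a quasisymmetric group to a M\"obius group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Hinkkanen and Markovic, a group of $K$-quasisymmetric homeomorphisms of the circle is conjugate to a M\"obius group by a $K_1$-quasisymmetric map, where $K_1$ depends only on $K$. We find the growth of the optimal constant: $\log K_1$ is comparable to $\sqrt K$ for large $K$. Equivalently, a group with an orbit of diameter $D$ in the universal Teichm\"uller space has a fixed point within distance $O(e^D)$ of that orbit, and this order is attained. The upper bound comes from a degree argument and the rigidity of infinitesimal earthquakes. The lower bound is given by free groups of piecewise M\"obius maps.
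\end{abstract}

\maketitle

\section{Introduction and results}

\subsection*{Quasisymmetric groups.}

Let $\D$ be the unit disk with its hyperbolic metric, and identify $\Mob$ with its group of conformal automorphisms. All homeomorphisms below preserve orientation. For a quasisymmetric homeomorphism $f$ of $S^1=\partial\D$, let $K(f)$ be the least maximal dilatation of a quasiconformal extension of $f$ to $\D$. A group $G$ of homeomorphisms of $S^1$ is {\it $K$-quasisymmetric} if $K(g)\leq K$ for all $g\in G$. It is a {\it quasisymmetric group} if this holds for some $K$.

Gehring and Palka \cite{GP} asked whether groups of uniformly bounded distortion are always conjugates of M\"obius groups. In dimension two, Sullivan \cite{Sul} and Tukia \cite{Tuk80} showed that they are. The proof takes, at each point, the center of a bounded set of conformal structures, and it conjugates a $K$-quasiconformal group to a conformal one by a $K$-quasiconformal map.

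\subsection*{The theorem of Hinkkanen and Markovic.}

No such pointwise construction exists on the circle. The problem was solved by Hinkkanen \cite{Hin85,Hin90} for several classes of groups, including the non-discrete ones, and by Markovic \cite{Mar} for discrete groups. To state the outcome, set
$$ K_1(K):=\sup_G\ \inf\{K(\phi)\ :\ \phi^{-1}G\phi\subset\Mob\}~, $$
where $G$ runs over the $K$-quasisymmetric groups. Then $K_1(K)$ is finite for every $K$ \cite{Mar}.

This leaves the quantitative problem open: how large is $K_1(K)$? In particular, is it at most a power of $K$, as in dimension two? We know of no earlier estimate for the growth of this function, apart from the trivial lower bound coming from $K\leq K(\phi)^2$. For finite subgroups of the mapping class group of a fixed surface, Durham \cite{Dur} showed that almost fixed points in Teichm\"uller space are close to fixed points, with constants depending on the surface.

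\subsection*{The optimal constant.}

Our main result gives the order of $\log K_1$.

\begin{theorem}\label{tm:main}
There are constants $c,C>0$ such that, for all sufficiently large $K$,
$$ \exp(c\sqrt K)\leq K_1(K)\leq \exp(C\sqrt K)~. $$
\end{theorem}

Each inequality comes from a more precise statement. A {\it box} $Q$ is given by two arcs of $S^1$ with disjoint closures. Its {\it modulus} $M(Q)$ is the modulus of the family of curves joining the two arcs in $\D$. Its {\it width} $w(Q)$ is the distance between the geodesics spanning the two complementary arcs. A {\it square} is a box of modulus $1$.

\begin{theorem}\label{tm:upper}
There is a universal constant $C$ with the following property. Let $G$ be a quasisymmetric group and let $R\geq1$. Suppose that no element of $G$ sends a box of modulus $>R$ to a box of modulus $<1/R$. Then there is a homeomorphism $\phi$ such that $\phi^{-1}G\phi\subset\Mob$ and
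$$ w(\phi Q)\leq CR\quad\text{for every square }Q~. $$
Moreover $K(\phi)\leq e^{2CR}$.
\end{theorem}

A $K$-quasisymmetric group satisfies the hypothesis with $R=\sqrt K$.

\begin{theorem}\label{tm:lower}
There is a universal constant $C$ such that, for all sufficiently large $T$, there is a $CT^2$-quasisymmetric group $G_T$, free of rank two, for which
$$ \phi^{-1}G_T\,\phi\subset\Mob\quad\text{implies}\quad K(\phi)\geq e^T/2~. $$
\end{theorem}

\subsection*{Fixed points and extensions.}

The universal Teichm\"uller space $\cT$ consists of the quasisymmetric homeomorphisms modulo post-composition by $\Mob$. Its metric is $d([f],[f'])=\frac12\log K(f'f^{-1})$, and quasisymmetric homeomorphisms act isometrically by pre-composition. In a complete CAT(0) space, a group with an orbit of diameter $D$ has a fixed point within distance $D$ of that orbit. The space $\cT$ behaves very differently.

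\begin{cor}\label{cr:fixed}
If the orbit of $x\in\cT$ under a group of quasisymmetric homeomorphisms has diameter at most $D$, then the group has a fixed point within distance $Ce^D$ of $x$. For all large $D$ there are examples in which every fixed point is at distance at least $ce^D$ from $x$. Here $c,C>0$ are universal.
\end{cor}

Epstein and Markovic \cite{EM} showed that quasiconformal extension to the disk cannot be made a homomorphism on the group of all quasisymmetric maps. On a quasisymmetric group it can, and we obtain the order of the resulting loss.

\begin{cor}\label{cr:ext}
The action of a $K$-quasisymmetric group extends to an action on $\D$ by $\exp(C\sqrt K)$-quasiconformal maps. For large $K$, it does not always extend to an action by $\exp(c\sqrt K)$-quasiconformal maps. Here $c,C>0$ are universal.
\end{cor}

\subsection*{Outline of the proofs.}

For Theorem \ref{tm:upper}, consider the boxes which some element of $G$ sends to a box of modulus $>R$. No two of them cross. Counting chains of such boxes, as Bowditch does with annulus systems \cite{Bow}, gives a $G$-invariant function on boxes. It satisfies the axioms of a measured lamination up to additive errors which do not depend on $R$ (section \ref{sc:coarse}). We need an invariant hyperbolic structure in which this function is universally bounded on squares.

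Kerckhoff \cite{Ker} finds invariant hyperbolic structures as critical points of length functions. We have no length function, but there is a quadratic differential which plays the role of its derivative. The proof then has two steps.
\begin{enumerate}
\item If this differential vanishes, the universal bound holds. Otherwise rescaling would produce a non-zero measured lamination whose infinitesimal earthquake is trivial (section \ref{sc:apriori}).
\item The same bound keeps the zeros in a compact set during a homotopy to the derivative of a genuine length function. A zero therefore exists (section \ref{sc:degree}).
\end{enumerate}
The second step takes place in finite dimension, and section \ref{sc:compact} allows us to pass to the limit.

For Theorem \ref{tm:lower} we make two generators with crossing axes both act, near their attracting points, as translations of length $2e^{-T}$. This cannot happen in a Fuchsian group. The construction, in section \ref{sc:example}, depends on a base point in the Cayley tree, and moving the base point has only a sparse effect. This device is familiar from uniformly bounded representations of free groups \cite{PS}. Here it gives sparse shears of size $O(T)$, whose dilatation is estimated in section \ref{sc:shear}.

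\section{Background material}\label{sc:back}

From now on $c$ and $C$ denote positive universal constants, which may change from line to line.

\subsection*{Boxes.}

Let $\cG$ be the space of unoriented complete geodesics of $\D$. Four distinct points $x_1,\dots,x_4\in S^1$ in positive cyclic order are the {\it corners} of a box $Q=I\times J$, with $I=[x_1,x_2)$ and $J=[x_3,x_4)$. We view $Q$ as the set of geodesics with one end in $I$ and one in $J$, so that $I\times J=J\times I$. Put $Q^\perp=[x_2,x_3)\times[x_4,x_1)$. Two boxes $Q,Q'$ {\it cross} if $Q'\subset Q^\perp$; this relation is symmetric.

Width and modulus are continuous and increase with $Q$. Each of them determines $Q$ up to $\Mob$. We have
\begin{equation}\label{eq:width}
\sinh^2\frac{w(Q)}2=\frac{|x_1-x_2|\,|x_3-x_4|}{|x_2-x_3|\,|x_4-x_1|}~,
\end{equation}
\begin{equation}\label{eq:mod}
M(Q)M(Q^\perp)=1~,\qquad M(fQ)\leq K(f)M(Q)~,\qquad M(Q)\geq w(Q)/\pi~.
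\end{equation}
For the last inequality, map $\D$ to a strip of height $\pi$ so that $I$ and $J$ are opposite segments of length $w(Q)$, and consider the vertical segments joining them.

Squares have width $w_0=2\operatorname{arcsinh}1$, and every box of width at most $w_0$ is contained in a square. The squares are the boxes $gQ_0$ with $g\in\Mob$, where
$$ Q_0=I_0\times(-I_0)~,\qquad I_0=[e^{-i\pi/4},e^{i\pi/4})~. $$

\begin{lemma}\label{lm:BA}
If a homeomorphism $\phi$ satisfies $w(\phi Q)\leq L$ for all squares $Q$, then $K(\phi)\leq e^{2L}$.
\end{lemma}

\begin{proof}
Normalize $\phi$ as an increasing homeomorphism of $\R$. The two boxes with corners $x-t,x,x+t,\infty$ are squares. By \eqref{eq:width}, the ratio $(\phi(x+t)-\phi(x))/(\phi(x)-\phi(x-t))$ lies in $[1/\rho,\rho]$ with $\rho=e^L$. By the Beurling--Ahlfors theorem \cite{BA}, such a map has a $\rho^2$-quasiconformal extension.
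\end{proof}

\subsection*{Quadratic differentials and length functions.}

For a holomorphic quadratic differential $q$ on $\D$, let $\|q\|(z)=|q(z)|(1-|z|^2)^2/4$ be its pointwise hyperbolic norm. We call $q$ {\it bounded} if this function is bounded. For $\gamma\in\cG$, let $\theta_\gamma$ be the differential which equals $dz^2/z^2$ in an upper half-plane model where $\gamma$ is the imaginary axis. Its constant multiples are the only holomorphic quadratic differentials invariant under all translations along $\gamma$.

Let $\Gamma\subset\Mob$ be a lattice. Its Teichm\"uller space $\cT(\Gamma)$ consists of the quasisymmetric maps $f$, fixing three given points, such that $\Gamma_f=f\Gamma f^{-1}\subset\Mob$. It is a contractible manifold of finite dimension, possibly a point. Its cotangent space at $f$ is the space of bounded $\Gamma_f$-invariant holomorphic quadratic differentials, and the cotangent bundle carries the topology of locally uniform convergence. We refer to \cite{Leh} for this theory.

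Choose a finite filling family of closed geodesics on the quotient of $\D$ by a torsion-free normal subgroup of finite index in $\Gamma$, and enlarge it so that the set of its lifts is $\Gamma$-invariant. Let $\alpha$ be the counting measure of this set of lifts. The total length $\ell$ of the family is a smooth proper function on $\cT(\Gamma)$, see \cite{Ker}. By Gardiner's formula \cite{Gar75},
\begin{equation}\label{eq:gardiner}
d\ell(f)\ \text{ is a fixed positive multiple of }\ \int_\cG\theta_\gamma\,d(f_*\alpha)(\gamma)~.
\end{equation}

\section{Coarse laminations}\label{sc:coarse}

A measured lamination assigns to each box a mass. The mass is additive, and it vanishes on at least one of $Q$ and $Q^\perp$. We allow bounded errors in these two properties.

\begin{defi}
A {\it coarse lamination} is a Borel function $u$ from boxes to $[0,\infty)$ such that:
\begin{enumerate}
\item[(L1)] $u(Q)\leq u(Q')$ if $Q\subset Q'$;
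\item[(L2)] $|u(Q)-u(Q')-u(Q'')|\leq2$ if $Q'$ and $Q''$ are obtained by cutting one of the arcs of $Q$ in two;
\item[(L3)] $\min(u(Q),u(Q^\perp))\leq1$ for all $Q$.
\end{enumerate}
We write $\|u\|$ for the supremum of $u$ over all squares.
\end{defi}

The axioms are topological: if $f$ is a homeomorphism, then $(f_*u)(Q)=u(f^{-1}Q)$ is again a coarse lamination. The norm, however, depends on the M\"obius structure.

\subsection*{Chains of boxes.}

A {\it chain} of length $n$ in $I\times J$ is a sequence of boxes $I_i\times J_i$, $1\leq i\leq n$, with $I_i\subset I$ and $J_i\subset J$, such that
$$ I_1<\dots<I_n~,\qquad J_1>\dots>J_n~. $$
Here $A<A'$ means that $A$ lies entirely before $A'$ in the oriented arc $I$ or $J$. For a family $\cB$ of boxes, let $N_\cB(Q)$ be the supremum of the lengths of the chains in $Q$ made of boxes of $\cB$. We call $\cB$ {\it non-crossing} if no two of its boxes cross.

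\begin{lemma}\label{lm:chains}
Let $\cB$ be a non-crossing family of boxes of width at least $\epsilon>0$, which is either countable or open in the space of boxes. Then $N_\cB$ is a coarse lamination, and $N_\cB(Q)\leq w(Q)/\epsilon$.
\end{lemma}

\begin{proof}
The segment realizing $w(Q)$ crosses in turn the disjoint strips determined by the boxes of a chain. This gives the inequality. The function is Borel when $\cB$ is countable. When $\cB$ is open it is lower semicontinuous, because the boxes of a chain can be slightly shrunk. Axiom (L1) is clear. Since $\cB$ is non-crossing, one of $N_\cB(Q)$ and $N_\cB(Q^\perp)$ is zero, which gives (L3).

For (L2), write $Q'=I\times J'$ and $Q''=I\times J''$ with $J'>J''$. At most one box of a chain in $Q$ meets both $Q'$ and $Q''$, so $N_\cB(Q)\leq N_\cB(Q')+N_\cB(Q'')+1$.

Conversely, take chains $(I'_i\times J'_i)_{i\leq n}$ in $Q'$ and $(I''_j\times J''_j)_{j\leq k}$ in $Q''$. We claim that $N_\cB(Q)\geq n+k-2$. By (L1) we may assume $n,k\geq2$. If $I''_1<I'_n$, the arcs $I''_1,I'_n,J''_1,J'_n$ occur in this cyclic order, and two boxes of $\cB$ cross. So $I''_1$ ends after $I'_n$ begins, and therefore $I'_{n-1}<I''_2$. Deleting the last box of the first chain and the first box of the second, we can concatenate them.
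\end{proof}

\section{An a priori estimate}\label{sc:apriori}

\subsection*{The differential of a coarse lamination.}

Let $q_0=dz^2$ on $\D$, and fix a Haar measure $dg$ on $\Mob$. Since $q_0$ is integrable, the number
\begin{equation}\label{eq:L1}
\int_{\Mob}\|g_*q_0\|(z)\,dg=\int_{\Mob}\|q_0\|(g^{-1}z)\,dg
\end{equation}
is finite and independent of $z$. If $u$ is a function on boxes for which $g\mapsto u(gQ_0)$ is essentially bounded, we can therefore define a bounded holomorphic quadratic differential
$$ \Psi_u=\int_{\Mob}u(gQ_0)\,g_*q_0\,dg~. $$
It satisfies $\Psi_{h_*u}=h_*\Psi_u$ for $h\in\Mob$. The goal of this section is the following estimate.

\begin{prop}\label{pr:apriori}
There is a universal constant $C_0$ such that every coarse lamination $u$ with $\|u\|<\infty$ and $\Psi_u=0$ satisfies $\|u\|\leq C_0$.
\end{prop}

We first compute $\Psi$ for measures.

\begin{lemma}\label{lm:measure}
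There is $\kappa>0$ such that, for every Radon measure $\lambda$ on $\cG$ with $g\mapsto\lambda(gQ_0)$ essentially bounded, the function $\int\|\theta_\gamma\|\,d\lambda(\gamma)$ is bounded on $\D$ and
$$ \Psi_\lambda=\kappa\int_\cG\theta_\gamma\,d\lambda(\gamma)~. $$
\end{lemma}

\begin{proof}
Let $\Theta_\gamma=\int_{\{g\,:\,\gamma\in gQ_0\}}g_*q_0\,dg$. Then $h_*\Theta_\gamma=\Theta_{h\gamma}$ for $h\in\Mob$, so $\Theta_\gamma=\kappa\theta_\gamma$ for a constant $\kappa$ independent of $\gamma$. Evaluate on a unit vector tangent to $\gamma$, where $\theta_\gamma$ takes the value $1$. We find that $\kappa$ is the integral of $dz(v)^2$, for the invariant measure, over the unit vectors $v$ tangent to geodesics of $Q_0$.

This integral is real, by the symmetry $z\mapsto\bar z$. A geodesic of $Q_0$ is radial at its ends, and its Euclidean direction turns monotonically through an angle less than $\pi$. That direction thus stays within $\pi/4$ of the real axis. So $\re dz(v)^2>0$ for almost every such $v$, and $\kappa>0$.

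Both assertions now follow from \eqref{eq:L1} and Fubini's theorem.
\end{proof}

\subsection*{Infinitesimal earthquakes.}

For a measured lamination $\lambda$, the differential $\int\theta_\gamma\,d\lambda$ represents, up to a constant factor, the infinitesimal earthquake along $\lambda$. The next lemma is thus a form of the uniqueness statement in the infinitesimal version, due to Gardiner \cite{Gar95}, of Thurston's earthquake theorem \cite{Thu}. We give a direct proof.

\begin{lemma}\label{lm:earthquake}
Let $\lambda\neq0$ be a Radon measure on $\cG$ whose support consists of pairwise disjoint geodesics. If $\int\|\theta_\gamma\|\,d\lambda$ is bounded, then $\int\theta_\gamma\,d\lambda\neq0$.
\end{lemma}

\begin{proof}
Use the upper half-plane, with the imaginary axis in the support of $\lambda$. If $\gamma$ has ends $x,y$, then $\theta_\gamma=F_\gamma(z)\,dz^2/z^2$, where
$$ F_\gamma(z)=\Big(\frac{x}{z-x}-\frac{y}{z-y}\Big)^2 $$
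and $y/(z-y)$ is read as $-1$ if $y=\infty$. On $\{\re\zeta\geq0\}\setminus\{0\}$, the function $k(\zeta)=(\zeta^{1/2}+\zeta^{-1/2})^{-1}$ has positive real part, and it decays like a power at $0$ and at $\infty$. Set
$$ P(\gamma)=\int_0^\infty F_\gamma(it)\,k(t)\,\frac{dt}t~. $$

For $\gamma$ in the support, the ends $x,y$ are both in $[0,\infty]$ or both in $[-\infty,0]$. In the first case $F_\gamma$ is holomorphic and bounded by $4$ on the second quadrant, and it is positive on the negative real axis. Rotating the contour gives
$$ \re P(\gamma)=\int_0^\infty F_\gamma(-r)\,\re k(ir)\,\frac{dr}r>0~. $$
The second case is symmetric.

Since $|F_\gamma(it)|=\|\theta_\gamma\|(it)$, Fubini's theorem applies to $\int P\,d\lambda$. If $\int\theta_\gamma\,d\lambda$ vanished, we would get $\int P\,d\lambda=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:apriori}]
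Suppose that $\Psi_{u_n}=0$ and that the finite numbers $\|u_n\|$ tend to infinity. Put $v_n=u_n/\|u_n\|$. After applying M\"obius transformations we have $v_n(Q_0)\geq1/2$.

Every box can be cut along a finite grid into boxes of width at most $w_0$. By (L1) and (L2), the sequence $v_n(Q)$ is therefore bounded for each $Q$. Fix a countable dense set $A\subset S^1$ containing the corners of $Q_0$. Along a subsequence, $v_n(Q)$ has a limit $v(Q)$ for every box with corners in $A$. By (L2), $v$ is additive under subdivision. Riemann sums with respect to $v$ then define a Radon measure $\lambda$ on $\cG$ such that
$$ \lambda(\operatorname{int}Q)\leq v(Q)\leq\lambda(\overline Q) $$
for those boxes. In particular $\lambda\neq0$.

If two geodesics of the support of $\lambda$ met transversally, one would be interior to $Q$ and the other to $Q^\perp$, for some box $Q$ with corners in $A$. Then $v(Q)$ and $v(Q^\perp)$ would both be positive, contrary to (L3). So the support consists of disjoint geodesics.

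By (L1), $v_n(Q)\to\lambda(Q)$ for every box with $\lambda(\partial Q)=0$. There are only countably many $x\in S^1$ such that the geodesics ending at $x$ have positive measure. Hence $v_n(gQ_0)\to\lambda(gQ_0)$ for almost every $g$. These functions of $g$ are bounded by $1$, and dominated convergence gives $\Psi_\lambda=0$. This contradicts Lemmas \ref{lm:measure} and \ref{lm:earthquake}.
\end{proof}

\section{Invariant hyperbolic structures}\label{sc:degree}

We now produce structures to which the a priori estimate applies. The constant in the next statement depends neither on the group nor on the family of boxes.

\begin{prop}\label{pr:degree}
Let $\Gamma\subset\Mob$ be discrete and finitely generated. Let $\cB$ be a non-crossing family which is the union of finitely many $\Gamma$-orbits of boxes. Then there is a homeomorphism $f$ with $f\Gamma f^{-1}\subset\Mob$ and $\|f_*N_\cB\|\leq C_0$.
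\end{prop}

We may assume that $\cB$ is not empty.

\subsection*{Reduction to lattices.}

\begin{lemma}\label{lm:lattice}
There is a lattice $\Gamma'\supset\Gamma$ such that $\Gamma'\cB$ is non-crossing.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is not a lattice. Its domain of discontinuity in $S^1$ is then non-empty, and has finitely many orbits of components. Choose a point in one component from each orbit. Let $X$ be the closure of the union of the orbits of these points and of the corners of the boxes of $\cB$. Let $U\subset\D$ be the convex hull of $X$. Each end of infinite area of $\D/\Gamma$ is cut off by finitely many complete geodesics, so $U/\Gamma$ has finite area.

By Poincar\'e's theorem, the reflections in the sides of $U$ generate a discrete group $W$ with fundamental domain $U$. The group $\Gamma$ normalizes $W$, and the orientation-preserving subgroup $\Gamma'$ of $W\rtimes\Gamma$ is a lattice.

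Let $Q,Q'\in\cB$ and $h\in\Gamma'\setminus\Gamma$. The tile $hU$ lies beyond a side of $U$. So the four corners of $hQ'$ lie in a closed arc whose interior misses $X$, and therefore between two consecutive corners of $Q$. Hence $hQ'$ does not cross $Q$.
\end{proof}

Since $N_\cB\leq N_{\Gamma'\cB}$, it is enough to treat the case of a lattice.

\subsection*{Proof of Proposition \ref{pr:degree}.}

Let $\Gamma$ be a lattice, and take $\alpha$ and $\ell$ as in section \ref{sc:back}. The number of geodesics of $\alpha$ meeting a ball of radius $1$ is bounded. All geodesics of a box $Q$ meet one segment of length $w(Q)$. So $\alpha(Q)$ is bounded in terms of $w(Q)$. By Lemma \ref{lm:chains}, the same holds for $N_\cB(Q)$.

\smallskip
{\it A path of coarse laminations.}
Let $\epsilon$ be the least width of a box of $\cB$. Choose $w_1\geq w_0$ so that $w(Q)\geq\epsilon$ implies $w(Q^\perp)\leq w_1$. Choose $t>0$ so that $t\alpha(Q)\leq1$ whenever $w(Q)\leq w_1$. Set
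$$ u_s=sN_\cB+t\alpha~,\qquad 0\leq s\leq1~. $$
Axioms (L1) and (L2) hold for $u_s$. For (L3), note that one of the boxes $Q,Q^\perp$ has both $N_\cB=0$ and width at most $w_1$. Indeed, if $N_\cB$ is positive on one of them we take the other, and otherwise we take the narrower one. Thus each $u_s$ is a $\Gamma$-invariant coarse lamination.

\smallskip
{\it A path of $1$-forms.}
For $f$ in a compact subset of $\cT(\Gamma)$, the preimages of squares under $f$ have bounded width, so $\|f_*u_s\|$ is bounded. The differential
$$ \eta_s(f)=\Psi_{f_*u_s} $$
is bounded and $\Gamma_f$-invariant. So $\eta_s$ is a $1$-form on $\cT(\Gamma)$, and it is affine in $s$.

We check that it is continuous in $f$. The boxes of width at least $\epsilon$ inside a given box form a compact set, and $\Gamma$ acts properly on boxes. Each box therefore contains only finitely many boxes of $\cB$. It follows that $u_s$ is locally constant at every box whose corners avoid a certain countable set, namely the corners of the boxes of $\cB$ and the ends of the geodesics of $\alpha$. If $f_n\to f$, we deduce that $u_s(f_n^{-1}gQ_0)\to u_s(f^{-1}gQ_0)$ for almost every $g$. Dominated convergence gives $\eta_s(f_n)\to\eta_s(f)$.

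By Lemma \ref{lm:measure} and \eqref{eq:gardiner}, $\eta_0$ is a positive multiple of $d\ell$.

\smallskip
{\it The zeros stay in a compact set.}
Suppose that $\eta_s(f)=0$. By Proposition \ref{pr:apriori}, every square has $f_*\alpha$-mass at most $C_0/t$. The geodesics meeting a ball of radius $1$ are covered by a universal number of squares. So the geodesics of $f_*\alpha$ have total length at most $C/t$ in each such ball. Integrate this bound over the centers of the balls in the quotient surface, whose area does not depend on $f$. We obtain $\ell(f)<\ell_1$, for a constant $\ell_1$ independent of $s$ and $f$.

\smallskip
{\it Existence of a zero.}
If $\cT(\Gamma)$ is a point, then $\eta_1=0$. Otherwise, since $\ell$ is proper and has no critical point in $\{\ell\geq\ell_1\}$, the set $V=\{\ell\leq\ell_1\}$ is a compact manifold with boundary and a deformation retract of $\cT(\Gamma)$. Hence $\chi(V)=1$. Use a Riemannian metric to regard the $\eta_s$ as vector fields. None of them vanishes on $\partial V$, and $\eta_0$ points outwards there. By the Poincar\'e--Hopf theorem, $\eta_1$ has a zero $f\in V$.

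In both cases Proposition \ref{pr:apriori} gives $\|f_*N_\cB\|\leq\|f_*u_1\|\leq C_0$. \qed

\section{Compactness}\label{sc:compact}

Proposition \ref{pr:degree} handles finitely many orbits of boxes at a time. The following lemma lets their number go to infinity.

\begin{lemma}\label{lm:compact}
Let $L>0$, and let $\psi_k$ be homeomorphisms of $S^1$ fixing three given points. Suppose that each box $Q$ with $w(Q)>L$ satisfies $w(\psi_kQ)\geq w_0$ for all large $k$. Then a subsequence converges uniformly to a homeomorphism $\psi$, and $w(\psi^{-1}Q)\leq L$ for every square $Q$.
\end{lemma}

\begin{proof}
Use an angular coordinate and lift to $\R$. By Helly's theorem, a subsequence converges pointwise to a non-decreasing map $\psi$. Because three points are fixed, its jumps and its intervals of constancy have length less than $2\pi$.

Suppose that $\psi$ jumps at $x$. Let $Q_\delta$ be the box with corners $x-\delta$, $x-\delta^2$, $x+\delta^2$, $x+\delta$. By \eqref{eq:width}, $w(Q_\delta)\to\infty$ as $\delta\to0$. For the images of the corners under $\psi$, the numerator in \eqref{eq:width} tends to $0$, while the denominator has a positive limit. For small $\delta$ this contradicts the hypothesis. So $\psi$ is continuous.

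Suppose that $\psi$ is constant on a maximal interval $[x,y]$ with $x<y$. For small $\delta$, the box with corners $x$, $y$, $y+\delta$, $x-\delta+2\pi$ has width greater than $L$. For the images of its corners the numerator in \eqref{eq:width} vanishes and the denominator does not. This is again a contradiction.

Thus $\psi$ is a homeomorphism, and the convergence is uniform by monotonicity. Boxes of width $>L$ are sent by $\psi$ to boxes of width $\geq w_0$. So $w(\psi^{-1}Q)\leq L$ when $w(Q)<w_0$, and by continuity also when $w(Q)=w_0$.
\end{proof}

\section{The dilatation of a sparse shear}\label{sc:shear}

We turn to the lower bound. Let $\Lambda,\Lambda'$ be finite families of disjoint complete geodesics, called {\it leaves}. A {\it shear} is a bijection $E:\D\setminus\Lambda\to\D\setminus\Lambda'$ which agrees with an element of $\Mob$ on each component, in such a way that the elements on the two sides of a leaf differ by a translation along that leaf. The translation may go in either direction, and its length is the {\it weight} of the leaf. We extend $E$ to each leaf by one of the two adjacent isometries. Then $E$ extends continuously to the points of $S^1$, where it gives a piecewise M\"obius homeomorphism.

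\begin{lemma}\label{lm:shear}
Let $T,N\geq1$. Let $E$ be a shear with weights at most $T$, such that each closed ball of radius $1$ meets at most $N$ leaves of $\Lambda$ and at most $N$ leaves of $\Lambda'$. Then its boundary map $f$ satisfies $K(f)\leq CN^2T^2$.
\end{lemma}

\begin{proof}
By a normal family argument, it suffices to find, for each finite set $Y\subset S^1$ with at least four points, a $CN^2T^2$-quasiconformal self-map of $\D$ which agrees with $f$ on $Y$. Let $h$ be the extremal such map and let $K$ be its dilatation. We assume $K>1$, and estimate $K$ by the length-area method.

\smallskip
{\it The extremal map.}
Call the components of $S^1\setminus Y$ and of $S^1\setminus f(Y)$ {\it sides}. Teichm\"uller's theorem, applied to the doubled disks, gives integrable holomorphic quadratic differentials $\Phi$ and $\Phi'$ on the source and the target. They extend across the sides and are real along them, and in their natural coordinates $h(x+iy)=x/K+iy$. In particular
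\begin{equation}\label{eq:areas}
\int_\D|\Phi'|=\frac1K\int_\D|\Phi|~.
\end{equation}
All but finitely many vertical trajectories are arcs joining two sides. Each of them is shortest, in the flat metric, among the curves joining these two sides. Indeed its double is a closed trajectory, and closed trajectories minimize length in their free homotopy classes. See \cite{Str} for these facts.

Let $d'$ be the distance defined by $|\Phi'|^{1/2}$ on the closed disk. The maps $f$ and $h$ send each side to the same side, and $h$ preserves vertical lengths. So a vertical arc $\tau$ of $\Phi$ as above, with ends $\tau^\pm$, satisfies
\begin{equation}\label{eq:height}
d'(f(\tau^-),f(\tau^+))\geq\int_\tau|\Phi|^{1/2}~.
\end{equation}

\smallskip
{\it A test metric.}
Below, $d$, $ds$, $dA$ and the balls $B(z,r)$ are hyperbolic. Let $\sigma(z)$ be the supremum of $\|\Phi'\|^{1/2}$ on $B(z,2)$. The mean value inequality gives $\sigma(z)^2\leq C\int_{B(z,3)}|\Phi'|$. The length of $\Lambda'$ in a ball of radius $3$ is at most $CN$. Therefore
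\begin{equation}\label{eq:sigma}
\int_\D\sigma^2\,dA\leq C\int_\D|\Phi'|~,\qquad
\int_{\Lambda'}\sigma^2\,ds\leq CN\int_\D|\Phi'|~.
\end{equation}

For $\gamma\in\Lambda$, let $\pi_\gamma$ be the orthogonal projection onto $\gamma$. Let $S_\gamma(z)$ be the segment of $E(\gamma)$ of length $2T+4$ centered at $E(\pi_\gamma z)$. Define
$$ \rho(z)=\sigma(Ez)+2\sum_{\gamma\in\Lambda,\ d(z,\gamma)\leq1}\ \int_{S_\gamma(z)}\sigma\,ds~. $$
We claim that
\begin{equation}\label{eq:osc}
d'(Ez,Ez')\leq\rho(z)\quad\text{whenever }d(z,z')\leq1~.
\end{equation}
To see this, follow the image of the segment $[z,z']$, filling each jump with a segment of the corresponding leaf. The first piece has flat length at most $\sigma(Ez)$. If $[z,z']$ meets $\gamma$, the jump takes place within distance $T+1$ of $E(\pi_\gamma z)$, so its flat length is at most $\int_{S_\gamma(z)}\sigma\,ds$. The next piece has hyperbolic length at most $1$. It lies in $B(y,2)$ for all $y$ in a subsegment of $S_\gamma(z)$ of length $1$, so its flat length satisfies the same bound. This proves \eqref{eq:osc}.

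By the Cauchy--Schwarz inequality,
$$ \rho(z)^2\leq2\sigma(Ez)^2+CNT\sum_{d(z,\gamma)\leq1}\int_{S_\gamma(z)}\sigma^2\,ds~. $$
The map $E$ preserves area. The projection $\pi_\gamma$ sends area on the $1$-neighborhood of $\gamma$ to $2\sinh 1$ times length on $\gamma$. Integrating and using \eqref{eq:sigma}, we get
\begin{equation}\label{eq:rho}
\int_\D\rho^2\,dA\leq 2\int_\D\sigma^2\,dA+CNT^2\int_{\Lambda'}\sigma^2\,ds\leq CN^2T^2\int_\D|\Phi'|~.
\end{equation}

\smallskip
{\it Length and area.}
Cut a vertical arc $\tau$ into arcs of hyperbolic length $1$, with ends $z_j$, $j\in\mathbb Z$. By \eqref{eq:osc}, $d'(Ez_j,Ez_{j+1})\leq2\rho(z)$ for every $z$ on the arc from $z_j$ to $z_{j+1}$. Summing over $j$ and using \eqref{eq:height} gives
$$ \int_\tau|\Phi|^{1/2}\leq2\int_\tau\rho\,ds~. $$
Integrate over the vertical arcs and apply the Cauchy--Schwarz inequality. This yields $\int_\D|\Phi|\leq4\int_\D\rho^2\,dA$. With \eqref{eq:areas} and \eqref{eq:rho}, we conclude that $K\leq CN^2T^2$.
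\end{proof}

\section{Free groups with two short generators}\label{sc:example}

\subsection*{Two tiles.}

Let $T$ be large, put $p=e^{-T}$, and define $q$ by $\sinh p\,\sinh q=\cosh1$. Then $q=T+O(1)$. Let $P_a\subset\D$ be the closed region containing $0$ and bounded by four geodesics:
\begin{itemize}
\item two sides, labeled $a$ and $a^{-1}$, orthogonal to the real diameter at distance $p$ from $0$;
\item two sides, labeled $b$ and $b^{-1}$, orthogonal to the imaginary diameter at distance $q$ from $0$.
\end{itemize}
Define $P_b$ in the same way, with $p$ and $q$ exchanged. By the formula for right-angled pentagons, in either tile the distance between an $a^{\pm1}$-side and a $b^{\pm1}$-side is $1$. The {\it midpoint} of a side is its intersection with the corresponding diameter.

The eight ends of the sides span an ideal octagon. Triangulate it by five diagonals, with the same pattern in both tiles. Let $H:P_a\to P_b$ send each triangle isometrically to the corresponding triangle, respecting the vertices. On each of the four half-planes of $P_a$ outside the octagon, let $H$ be the isometry used on the adjacent triangle.

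The eight vertices of $P_a$ have real parts $\pm\tanh p$ and $\pm1/\cosh q$, which are asymptotic to $\pm p$ and $\pm p/\cosh1$. Their mutual Euclidean distances are thus at least $cp$, and the same holds in $P_b$. So the centers of all the triangles are within distance $T+O(1)$ of $0$. It follows that
\begin{equation}\label{eq:move}
\text{each isometry occurring in $H$ moves $0$ by at most $CT$.}
\end{equation}

\subsection*{Tilings.}

Let $F$ be the free group on $a,b$. A {\it pattern} is a function $s:F\to\{a,b\}$. Given a pattern, take a copy $P(v)$ of $P_{s(v)}$ for each $v\in F$. For $x\in\{a,b\}$, glue the side $x$ of $P(v)$ to the side $x^{-1}$ of $P(vx)$, matching midpoints and respecting the orientations of the tiles. Distinct sides of a tile are at distance at least $2p$. The result is therefore a complete simply connected hyperbolic surface $\D_s$, isometric to $\D$.

For two patterns $s,s'$, define $E_{s',s}:\D_s\to\D_{s'}$ tile by tile. On $P(v)$ it is the identity if $s(v)=s'(v)$, and it is $H^{\pm1}$ otherwise. The isometries used on adjacent pieces agree at the ends of their common geodesic. So $E_{s',s}$ induces a bijection between the ideal points of the tiles which preserves cyclic order. These points are dense in the circles at infinity, because the tilings are locally finite. We obtain homeomorphisms $f_{s',s}:\partial\D_s\to\partial\D_{s'}$ with
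$$ f_{s'',s'}\circ f_{s',s}=f_{s'',s}~. $$

For $h\in F$, let $hs$ be the pattern $v\mapsto s(h^{-1}v)$. Sending $P(v)$ to $P(hv)$ defines an isometry $h:\D_s\to\D_{hs}$, and $h\circ f_{s',s}=f_{hs',hs}\circ h$. Consequently
$$ g_h=f_{s,hs}\circ h $$
defines an action of $F$ on $\partial\D_s$.

For the constant pattern $s_0=a$, this is the action of a torsion-free Fuchsian group in which $a$ and $b$ are hyperbolic with crossing axes. For any $s$, the map $f_{s_0,s}$ conjugates the action on $\partial\D_s$ to this one.

\subsection*{The group $G_T$.}

From now on $s$ is the following pattern. We put $s(1)=a$. For $v\neq1$, we let $s(v)$ be the last letter of the reduced word $v$, with its sign ignored. In the Cayley tree, $s(v)$ is the label of the first edge from $v$ towards $1$. Identify $\D_s$ with $\D$, and set $G_T=\{g_h : h\in F\}$.

\begin{lemma}\label{lm:uniform}
The group $G_T$ is $CT^2$-quasisymmetric.
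\end{lemma}

\begin{proof}
Fix $h\in F$. For $v\neq h$, the value $(hs)(v)$ is the label of the first edge from $v$ towards $h$. So $s$ and $hs$ can differ only at the two ends of the segment $[1,h]$ of the tree, and at those interior vertices of this segment where the label changes. Call the corresponding tiles {\it exceptional}. They are finite in number and linearly ordered. The map $E_{s,hs}$ is a shear whose leaves are their sides and diagonals.

Suppose that a geodesic segment, in either tiling, joins the $i$-th exceptional tile to the $j$-th, with $i<j$. It crosses each of the $j-i-1$ intermediate exceptional tiles between an $a^{\pm1}$-side and a $b^{\pm1}$-side. So its length is at least $j-i-1$. Hence a closed ball of radius $1$ meets at most $4$ exceptional tiles, and at most $36$ leaves.

By \eqref{eq:move}, the weight of a diagonal is at most $CT$. The midpoint of a side is within distance $q$ of the centers of the two adjacent tiles. By \eqref{eq:move} again, both isometries adjacent to that side send its midpoint to within $CT$ of the midpoint of the image side. So the weights of the sides are also at most $CT$. Lemma \ref{lm:shear} now gives $K(g_h)=K(f_{s,hs})\leq CT^2$.
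\end{proof}

\begin{lemma}\label{lm:short}
For $x\in\{a,b\}$, the map $g_x$ agrees near its attracting fixed point with a hyperbolic element of $\Mob$ of translation length $2p$.
\end{lemma}

\begin{proof}
The tiles $P(v)$ such that the reduced word $v$ begins with $x$ form a half-plane. For these $v$ we have $s(xv)=s(v)$. So $g_x$ is induced by a single isometry on the ideal boundary of this half-plane. For $k\geq1$ the isometry sends $P(x^k)$ to $P(x^{k+1})$, respecting labels, and these tiles are all copies of $P_x$. It is therefore the translation of length $2p$ along the geodesic through the midpoints of their $x^{\pm1}$-sides. Its attracting point is interior to the ideal boundary of the half-plane.
\end{proof}

\section{Proof of the main results}

\subsection*{Proof of Theorem \ref{tm:upper}.}

The hypotheses pass to the closure of $G$ in the group of homeomorphisms, so we assume that $G$ is closed. By the theorem of Hinkkanen and Markovic, $G=\phi_0\Gamma\phi_0^{-1}$ for some quasisymmetric map $\phi_0$ and some closed subgroup $\Gamma\subset\Mob$. No bound on $K(\phi_0)$ will be used. Let
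$$ \cB=\{Q\ :\ M(gQ)>R\text{ for some }g\in G\}~. $$
This family is open and $G$-invariant, and by hypothesis its boxes have modulus at least $1/R$.

It is also non-crossing. Indeed, suppose that $Q'\subset Q^\perp$, with $M(gQ)>R$ and $M(g'Q')>R$. Then $M(g'Q)<1/R$ by \eqref{eq:mod}, and the element $g'g^{-1}$ violates the hypothesis.

Put $n=\lfloor C_0\rfloor+1$ and $L=n\pi R$. If $w(Q)>L$, cut the segment realizing $w(Q)$ into $n$ equal parts by orthogonal geodesics. This gives a chain of $n$ boxes of width $>\pi R$, hence of modulus $>R$. Thus
\begin{equation}\label{eq:wide}
w(Q)>L\quad\text{implies}\quad N_\cB(Q)\geq n>C_0~.
\end{equation}
We look for a conjugacy $\phi$ with $w(\phi Q)\leq L$ for all squares $Q$. There are two cases.

\smallskip
{\it Case 1: $\Gamma$ contains an elliptic or parabolic one-parameter subgroup.}
A bounded holomorphic quadratic differential invariant under such a subgroup is zero. Indeed it would be a multiple of $dz^2/z^2$ on the disk, or of $dz^2$ on the half-plane. Since $\phi_0$ is quasisymmetric, the widths of the boxes of $\phi_0^{-1}\cB$ are bounded below. By Lemma \ref{lm:chains}, $u=N_{\phi_0^{-1}\cB}$ is a $\Gamma$-invariant coarse lamination with $\|u\|<\infty$. So $\Psi_u=0$, and $\|u\|\leq C_0$ by Proposition \ref{pr:apriori}. By \eqref{eq:wide} we can take $\phi=\phi_0$.

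\smallskip
{\it Case 2: $\Gamma$ contains no such subgroup.}
Then $\Gamma$ is either discrete, or contains the group of all translations along a geodesic with index at most $2$. In both situations there is an increasing sequence of finitely generated discrete subgroups $\Gamma_k$ whose union is dense in $\Gamma$.

Let $(Q_j)_{j\geq1}$ be a dense sequence in $\cB$. Let $\cB_k$ be the union of the $\Gamma_k$-orbits of $\phi_0^{-1}Q_1,\dots,\phi_0^{-1}Q_k$. Proposition \ref{pr:degree}, applied to $\Gamma_k$ and $\cB_k$, gives a map $f_k$. Set $\psi_k=f_k\phi_0^{-1}$, and post-compose it with a M\"obius transformation so that it fixes three given points.

Suppose that $w(Q)>L$. The boxes of the chain used for \eqref{eq:wide} can be slightly shrunk, and then replaced by nearby boxes $Q_j$. So $N_{\cB_k}(\phi_0^{-1}Q)>C_0$ for all large $k$. For these $k$ the box $\psi_kQ$ is not contained in a square, and $w(\psi_kQ)>w_0$.

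By Lemma \ref{lm:compact}, a subsequence of $(\psi_k)$ converges to a homeomorphism $\psi$, and $\phi=\psi^{-1}$ sends squares to boxes of width at most $L$. The group $\Mob$ is closed among homeomorphisms. Hence $\psi$ conjugates each $\phi_0\Gamma_k\phi_0^{-1}$ into $\Mob$, and by density it does the same for $G$.

\smallskip
In both cases Lemma \ref{lm:BA} gives $K(\phi)\leq e^{2L}$. \qed

\subsection*{Proof of Theorem \ref{tm:lower}.}

By Lemma \ref{lm:uniform}, only the bound on $K(\phi)$ remains. Let $\phi$ be quasisymmetric with $\phi^{-1}G_T\phi\subset\Mob$. This M\"obius group is topologically conjugate to the group of the constant pattern. So it is discrete and torsion-free, and its generators $\phi^{-1}g_a\phi$ and $\phi^{-1}g_b\phi$ are hyperbolic with crossing axes. In this situation the translation lengths satisfy
$$ \sinh(\ell_a/2)\,\sinh(\ell_b/2)\geq1~, $$
see \cite[\S11.6]{Bea}. Choose $x\in\{a,b\}$ with $\ell_x>1$.

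Let $A=\phi^{-1}g_x\phi$, let $\xi$ be its attracting point, and let $y\neq\xi$ be close to $\xi$. As $k\to\infty$, the distance $|A^ky-\xi|$ is comparable to $e^{-k\ell_x}$. By Lemma \ref{lm:short}, $|\phi(A^ky)-\phi(\xi)|$ is comparable to $e^{-2pk}$. Mori's theorem \cite{Ahl} says that $\phi$ is H\"older continuous with exponent $1/K(\phi)$. Therefore $2p\geq\ell_x/K(\phi)$, and $K(\phi)\geq e^T/2$. \qed

\subsection*{Proof of Theorem \ref{tm:main} and of the corollaries.}

By \eqref{eq:mod}, a $K$-quasisymmetric group satisfies the hypothesis of Theorem \ref{tm:upper} with $R=\sqrt K$. So $K_1(K)\leq\exp(C\sqrt K)$ for all $K\geq1$. The lower bound follows from Theorem \ref{tm:lower}, with $T$ chosen so that $CT^2=K$.

For Corollary \ref{cr:fixed} we may assume $x=[\mathrm{id}]$, after conjugating the group $G$. The orbit has diameter at most $D$ exactly when $G$ is $e^{2D}$-quasisymmetric. A point $[\psi]$ is fixed exactly when $\psi G\psi^{-1}\subset\Mob$, and its distance to $x$ is $\frac12\log K(\psi)$. Both assertions follow from the bounds just proved, with $\sqrt K=e^D$.

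For Corollary \ref{cr:ext}, conjugate the M\"obius action on $\D$ by an extremal extension of $\phi$. This gives an action by $K(\phi)^2$-quasiconformal maps. Conversely, suppose that the action of $G_T$ extends to an action by $K'$-quasiconformal maps. By \cite{Sul,Tuk80}, a $K'$-quasiconformal self-map of $\D$ conjugates it to a M\"obius action. So $K'\geq e^T/2$ by Theorem \ref{tm:lower}. \qed

\section{Some concluding remarks}

\subsection*{Another proof of Markovic's theorem.}

In the proof of Theorem \ref{tm:upper}, the quasisymmetry of $\phi_0$ was used only in Case 1, where $G$ is not discrete. For discrete $G$ a topological conjugacy is enough. Quasisymmetric groups are convergence groups, so such a conjugacy is provided by the theorem of Tukia, Gabai and Casson--Jungreis \cite{Tuk88,Gab,CJ} that discrete convergence groups of the circle are topologically conjugate to Fuchsian groups. The argument therefore also derives Markovic's theorem from the convergence group theorem.

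\subsection*{Optimality of Theorem \ref{tm:upper}.}

The linear dependence on $R$ cannot be improved. The group $G_T$ satisfies the hypothesis with $R=CT$. By Theorem \ref{tm:lower} and Lemma \ref{lm:BA}, for every conjugacy $\phi$ the supremum of $w(\phi Q)$ over the squares is at least $(T-\log2)/2$.

\subsection*{Remaining questions.}

The constant $C_0$ comes from a compactness argument, so we obtain no numerical value for the upper constant in Theorem \ref{tm:main}. We do not know whether $K^{-1/2}\log K_1(K)$ converges. The examples rely on the branching of the Cayley tree, and it would be interesting to find the optimal bound for amenable groups, or for groups conjugate to cocompact lattices.

\end{document}
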